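# Blow-up and mass quantization for the critical unstable thin-film equation in dimensions two to five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the masses for which the mass-critical unstable thin-film equation with linear mobility has global solutions on $\mathbb R^d$, $2\le d\le5$. If the mass exceeds the critical value $M_c$ and is not an integer multiple of it, then every solution blows up in finite time. Neither symmetry nor a sign of the energy is assumed. Every global solution of mass $kM_c$, $k\geq2$, splits as $t\to\infty$ into $k$ stationary droplets with time-dependent positions and scales. The proof combines a gradient estimate, whose error is controlled by the energy dissipation alone, with a convexity property of the energy in a Lagrangian mass coordinate.

## 1. Introduction

### 1.1. The equation and its properties

We study non-negative solutions of

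$$\partial_tu=-\operatorname{div}(u\nabla\Delta u)-\operatorname{div}(u\nabla u^p),\qquad p=1+\frac2d, \tag{1}$$

on $\mathbb R^d$, where $2\le d\le 5$ throughout. For $d=2$, one may think of $u$ as the height of a liquid film in which surface tension competes with a destabilizing long-wave force. The equation conserves the mass $M=\int u$. It is the $L^2$-Wasserstein gradient flow of the energy

$$\mathcal E(v)=\frac12\int|\nabla v|^2-\frac1{p+1}\int v^{p+1},$$

whose first variation is the pressure $\mu=-\Delta v-v^p$. The exponent $p$ is critical: both parts of $\mathcal E$ are multiplied by $\lambda^{d+2}$ under the mass-preserving rescaling

$$v^{\lambda,y}(x)=\lambda^dv(y+\lambda x).$$

We use the sharp Gagliardo–Nirenberg inequality of Liu and Wang [15]. There is a radial, non-increasing, compactly supported function $Q\in C^1(\mathbb R^d)$ that solves $\Delta Q+Q^p=1$ in the ball $\{Q>0\}$. With $M_c=\int Q$, every non-negative $v\in H^1$ of mass $M$ satisfies

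$$\mathcal E(v)\ge\frac12\Big(1-(M/M_c)^{2/d}\Big)\int|\nabla v|^2, \tag{2}$$

and equality holds for the multiples of $Q$. We call $Q_{\lambda,y}=\lambda^{-d}Q((\cdot-y)/\lambda)$ a *droplet*. Each droplet has mass $M_c$, and finite sums of droplets with disjoint supports are stationary solutions.

By (2), there is no blow-up for $M<M_c$. On the other hand, the second moment $\mathcal I(v)=\int|x|^2v$ obeys

$$\frac{d}{dt}\mathcal I(u)=2(d+2)\,\mathcal E(u), \tag{3}$$

so solutions of negative energy have a finite lifespan. These two observations say nothing about data with $M>M_c$ and non-negative energy, such as several distant bumps of subcritical mass. Our aim is to decide their fate.

### 1.2. Definition of solutions

Let $\mathcal X$ be the set of non-negative functions in $H^1(\mathbb R^d)\cap L^1(\mathbb R^d)$. For $v\in\mathcal X$ and $\zeta\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, put

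$$N(v,\zeta)=\int\Big[\frac12v^2\Delta\operatorname{div}\zeta-\frac12|\nabla v|^2\operatorname{div}\zeta-\nabla v\cdot\nabla\zeta\,\nabla v+\frac p{p+1}v^{p+1}\operatorname{div}\zeta\Big].$$

If $v\in H^2$, then $N(v,\zeta)=-\int\mu\operatorname{div}(v\zeta)$. The dissipation is

$$\mathcal D(v)=\sup_\zeta\Big\{2N(v,\zeta)-\int v|\zeta|^2\Big\}\quad\text{if }v\in H^2,$$

and $\mathcal D(v)=\infty$ otherwise. If it is finite, there is a unique $g\in L^2$, vanishing on $\{v=0\}$, such that $N(v,\zeta)=\int\sqrt v\,g\cdot\zeta$. Moreover, $\mathcal D(v)=\|g\|_2^2$. Formally, $g=\sqrt v\,\nabla\mu$.

**Definition 1.** A *solution* on $[0,T)$ with datum $u_0$ is a weakly $H^1$-continuous curve $u:[0,T)\to\mathcal X$ with $u(0)=u_0$, constant mass and locally bounded second moment, such that

$$\frac d{dt}\int\psi u=-N(u,\nabla\psi)\qquad\text{in distributions, for all }\psi\in C_c^\infty(\mathbb R^d), \tag{4}$$

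$$\mathcal E(u(t))+\int_s^t\mathcal D(u)\le\mathcal E(u(s))\qquad\text{for $s=0$ and a.e. $s$, and all }t\in(s,T). \tag{5}$$

It is *maximal* if it has no extension, and *global* if $T=\infty$.

Solutions are continuous in $L^1\cap L^2$, by compactness. Testing (4) with cut-off versions of $|x|^2$ gives (3).

### 1.3. Main results

The first statement provides solutions for data of any mass. Its proof follows known lines and is given in the appendix.

**Theorem 2.** *For each $u_0\in\mathcal X$ with $\mathcal I(u_0)<\infty$, there is a maximal solution. Every maximal solution with $T<\infty$ satisfies $\limsup_{t\uparrow T}\|\nabla u(t)\|_2=\infty$.*

Our main results are the following.

**Theorem 3.** *Let $M>M_c$ and $M/M_c\notin\mathbb N$. Then every maximal solution of mass $M$ blows up in finite time. Its lifespan is bounded in terms of $d$, $M$, and upper bounds on $\mathcal E(u_0)$ and $\mathcal I(u_0)$.*

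**Theorem 4.** *Let $u$ be a global solution of mass $M>M_c$, so that $M=kM_c$ with an integer $k\ge2$. Then there are droplets $Q^i(t)=Q_{\lambda_i(t),x_i(t)}$, $i=1,\dots,k$, such that*

$$\Big\|u(t)-\sum_{i=1}^kQ^i(t)\Big\|_1+\sum_{i<l}\big\|\min\{Q^i(t),Q^l(t)\}\big\|_1\to0\qquad\text{as }t\to\infty,$$

*and $\lambda_i(t)+|x_i(t)|=o(t^{1/(d+4)})$.*

**Remark 5.**

1. *Sharpness:* The set of positive masses that admit a global solution is exactly $(0,M_c)\cup M_c\mathbb N$. In particular, any small change in the mass of a stationary state with two or more droplets leads to blow-up, even if mass is removed.
2. *Uniqueness:* Uniqueness of solutions is not known and is not needed. The theorems apply to every solution in the sense of Definition 1.
3. *Scales:* We do not claim that $\lambda_i(t)$ and $x_i(t)$ converge. In particular, concentration in infinite time is not excluded.
4. *Dimension:* The restriction $d\le5$ comes from the embedding $W^{1,6}\subset C^0$. We do not know whether the theorems hold for $d\ge6$.

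### 1.4. Relation to the literature

In one dimension, Bertozzi and Pugh identified the critical exponent [4] and proved blow-up for negative energy [5]. Witelski, Bernoff and Bertozzi [23] found the critical mass and studied the self-similar solutions; see also [20, 21].

Liu and Wang [15] determined $M_c$ in higher dimensions. Their blow-up result for $M>M_c$ rests on (3), and thus on data of negative energy. Carrillo, Esposito, Falcó and Fernández-Jiménez [7] constructed global solutions for $M<M_c$ and listed the long-time behavior as open. Bian [6] studied steady states under regularity assumptions on the support, as well as thresholds for $p>1+2/d$. We know of no earlier result that decides which supercritical masses allow global solutions of (1), or that describes these solutions.

Blow-up away from a discrete set of masses is known for suitable data in the planar Keller–Segel system [11]. Our compactness argument is a degenerate, fourth order relative of Struwe's decomposition [22]. The passage from sequences of times to all times uses the energy cost of changing a bubble, in the spirit of [12].

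Lemma 6 is an inequality of Bernis type [3]. Such inequalities were extended to several dimensions by Grün [10], and to a range of mobilities that includes the linear one by Giacomelli, Grün and Utley [9]. We give a proof because we need it at low regularity. Proposition 7 is an integral version of the gradient bounds of Modica [17] and Li–Yau [13].

The symmetry proof uses moving planes [2, 19]. Expressing the Dirichlet energy in a Lagrangian mass coordinate is a familiar device in one dimension, see for instance Osberger and Matthes [18]. The coordinate we use counts mass in horizontal layers and is that of Delgadino, Yan and Yao [8].

### 1.5. Key estimates

In self-similar variables, a global solution is almost stationary at most large times. We therefore have to classify almost stationary sequences. For $M\geq M_c$, the energy gives no $H^1$-bound, and droplets of very different sizes may touch.

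The first key estimate is

$$\int_{\{v>0\}}\Big(\frac{|\nabla v|^2}{2v}-\Lambda\big(|\mu|+v^p\big)\Big)_+^3\le C\,\mathcal D(v).$$

It bounds the slope of $v$ by the pressure and the height *at the same point*. The error does not grow when a highly concentrated droplet is nearby. This lets us extract one profile at a time, each with zero contact angle.

The second key estimate is a tangent inequality for $\mathcal E$ in the mass coordinate, see (14). It shows that stationary profiles have mass $M_c$ and spreading profiles have mass less than $M_c$. Finally, a balance of forces shows that a spreading profile cannot coexist with concentrated droplets.

### 1.6. Structure of the paper

Section 2 contains the a priori estimates, and Section 3 the classification of profiles. In Section 4 we decompose almost stationary sequences. Theorems 3 and 4 are proved in Section 5.

## 2. A priori estimates

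In this section, $v\in\mathcal X$ has finite dissipation $\mathcal D=\mathcal D(v)$. Constants depend only on $d$ unless indicated otherwise. Put

$$q=\frac{|\nabla v|^2}{2v},\qquad\kappa=|\mu|+v^p,$$

with $q=0$ on $\{v=0\}$. Note that $|\Delta v|\le\kappa$. Under $v\mapsto v^{\lambda,y}$, the functions $\mu,q,\kappa$ gain the factor $\lambda^{d+2}$, and $\mathcal D$ gains the factor $\lambda^{2d+6}$.

### 2.1. Regularity from finite dissipation

**Lemma 6.** *We have $v\in W^{2,3}(\mathbb R^d)$ and $q\in L^3$. In particular, $v$ is continuous and vanishes at infinity. Further, $\mu\in H^1_{\rm loc}(\{v>0\})$ and $\sqrt v\,\nabla\mu=g$. If $\|v\|_{H^1}\le R$, then*

$$\|v\|_{W^{2,3}}\le C_R(1+\mathcal D^{1/3}). \tag{6}$$

*Proof.* For $2\le s\le3$,

$$\|q\|_s\le C\|\nabla^2v\|_s\le C\|\Delta v\|_s. \tag{7}$$

The first inequality is that of Lions and Villani [14]. It follows by integrating $|\nabla v|^{2s}(v+\varepsilon)^{-s}$ by parts, for mollified $v$. The second is the Calderón–Zygmund inequality. Since $v\in H^2$, we have $\mu,q\in L^2$ and $v^p\in L^2\cap L^3$.

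By the definition of $g$, we have $\nabla(v\mu)=\mu\nabla v+\sqrt v g\in L^1$. Hence $\mu_\varepsilon=v\mu/(v+\varepsilon)$ has the weak gradient

$$\nabla\mu_\varepsilon=\frac{\sqrt v\,g}{v+\varepsilon}+\frac{\varepsilon\mu\nabla v}{(v+\varepsilon)^2}.$$

Suppose that $\Delta v\in L^s$ for some $s\in[2,3)$, and let $\sigma=4s/(s+1)$. Define $\beta(t)=\operatorname{sgn}(t)\,T(|t|)^{\sigma-1}$ with $T(t)=nt/(n+t)$. Then $\beta(\mu_\varepsilon)\nabla v\in W^{1,1}(\mathbb R^d)$, so its divergence has integral zero.

Now let $\varepsilon\to0$. Both $\beta'(t)$ and $|t|^{-1/2}\beta'(t)$ are bounded, so the two terms containing $\nabla\mu_\varepsilon$ are dominated by multiples of $|\mu|^{1/2}|g|\sqrt q$ and $|\mu|q$. The second one tends to zero pointwise. Thus

$$\int\beta(\mu)(\mu+v^p)=\int_{\{v>0\}}\beta'(\mu)\,\frac{g\cdot\nabla v}{\sqrt v}.$$

With $X=\|T(|\mu|)\|_\sigma<\infty$, Hölder's inequality gives

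$$X^\sigma\le C\mathcal D^{1/2}X^{\sigma-2}\|q\|_s^{1/2}+X^{\sigma-1}\|v^p\|_\sigma.$$

Letting $n\to\infty$ and using (7), we get

$$\|\Delta v\|_\sigma\le C\big(\mathcal D^{1/4}\|\Delta v\|_s^{1/4}+\|v^p\|_\sigma\big).$$

Iterate this from $s=2$. The exponents increase to $3$ and the norms stay bounded. Hence $\Delta v\in L^3$, and in the limit $\|\Delta v\|_3\le C(\mathcal D^{1/3}+\|v^p\|_3)$.

The Gagliardo–Nirenberg inequality gives $\|v^p\|_3\le C\|\nabla^2v\|_3^{\theta}\|v\|_2^{p-\theta}$ with $\theta=(3p-2)/(6p-5)<1$. This proves (6). Finally, the claim on $\nabla\mu$ follows by dividing $v\mu$ by $v$ on the open set $\{v>0\}$. ∎

Fix a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Then $\chi_\eta=\chi(v/\eta)$ has compact support in $\{v>0\}$, and

$$|\nabla\chi_\eta||\nabla v|\le Cq\,\mathbf 1_{\{\eta<v<2\eta\}}. \tag{8}$$

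### 2.2. The gradient estimate

**Proposition 7.** *There is $\Lambda=\Lambda(d)\geq1$ such that $z=(q-\Lambda\kappa)_+$ satisfies $\int z^3\le C\mathcal D$.*

*Proof.* We work in $\{v>0\}$, where $v\in H^3_{\rm loc}$. Since $\nabla^2v,q\in L^3$ and $\nabla v\in L^6$, we have $v\nabla q=\nabla^2v\nabla v-q\nabla v\in L^2$. Moreover,

$$\operatorname{div}(v\nabla q)=|\nabla^2v|^2-\nabla v\cdot\nabla q-q\Delta v+\nabla v\cdot\nabla\Delta v$$

holds in $L^{3/2}_{\rm loc}$, and $z\in H^1_{\rm loc}\cap L^3$. Let $\alpha=d/(d-1)$ and $b=\Lambda pv^p$, and consider the vector field

$$Y=zv\nabla q-zb\nabla v-(\alpha-\tfrac12)z^2\nabla v.$$

By the regularity just noted, its divergence is locally integrable and given by the product rule. It vanishes a.e. on $\{z=0\}$.

On $\{z>0\}$ we have $z\le q$, $b\le pq$ and $|\Delta v|\le q/\Lambda$. There, put

$$a=\frac{\nabla v\cdot\nabla z}{2q},\qquad e=\Lambda\frac{\nabla v\cdot\nabla|\mu|}{2q},$$

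so that $2qa^2\le v|\nabla z|^2$ and $2qe^2\le\Lambda^2|g|^2$. Differentiating $q=z+\Lambda\kappa$ gives

$$\nabla q=\nabla z+b\frac{\nabla v}v+\Lambda\nabla|\mu|,\qquad\nabla v\cdot\nabla q=2q(a+b+e).$$

Hence the second derivative of $v$ in the direction of $\nabla v$ is $v_{nn}=q+a+b+e$. Also,

$$|\nabla^2v|^2\ge v_{nn}^2+\frac{(\Delta v-v_{nn})^2}{d-1}\ge\alpha v_{nn}^2-2|v_{nn}||\Delta v|.$$

The remaining ingredients of $\operatorname{div}Y$ are

$$\begin{aligned}
v\nabla q\cdot\nabla z&=v|\nabla z|^2+2qab+\Lambda v\nabla|\mu|\cdot\nabla z,\\
\operatorname{div}(zb\nabla v)&=2qab+2pqbz+zb\Delta v,\\
\operatorname{div}(z^2\nabla v)&=4qza+z^2\Delta v,\\
|\nabla v\cdot\nabla\Delta v|&\le\sqrt{2q}\,|g|+2pq^2/\Lambda.
\end{aligned}$$

Let $S^2=v|\nabla z|^2+zq^2$. The terms that contain $e$, $\nabla\mu$, $\Delta v$ or $\nabla\Delta v$ are bounded by $C\Lambda|g|S+CS^2/\Lambda$. Collecting the others, we obtain

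$$\operatorname{div}Y\ge v|\nabla z|^2+z\big[\alpha(q+a+b)^2-4\alpha qa-2(p+1)qb\big]-C\Lambda|g|S-\frac C\Lambda S^2.$$

The bracket equals

$$\alpha(a+b-q)^2+\gamma qb,\qquad\gamma=4\alpha-2(p+1)=\frac4{d(d-1)}\in(0,2].$$

Now $\frac12v|\nabla z|^2\ge za^2$, and

$$a^2+(a+b-q)^2+\gamma qb\ge\tfrac12(b-q)^2+\gamma qb\ge\tfrac\gamma4(b+q)^2\geq\tfrac\gamma4q^2.$$

For $\Lambda$ large, it follows that $\operatorname{div}Y\ge cS^2-C|g|^2$.

Multiply by $\chi_\eta$ and integrate. Since $|Y|\le Cq(|\nabla^2v|+q)|\nabla v|$, estimate (8) and Lemma 6 give $\int Y\cdot\nabla\chi_\eta\to0$ as $\eta\to0$. Therefore $\int z^3\le\int S^2\le C\mathcal D$. ∎

Since $|\nabla\sqrt v|^2=q/2$ and $d<6$, Morrey's inequality yields, for every ball $B$ and all $x,y\in B$,

$$\big|\sqrt{v(x)}-\sqrt{v(y)}\big|^2\le C|x-y|^{2-d/3}\big(\|\kappa\|_{L^3(B)}+\mathcal D^{1/3}\big). \tag{9}$$

### 2.3. Local bounds on the pressure

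**Lemma 8.** *Let $0<s\le3$ and $n=3(d+2)$. For $\phi\in C_c^\infty$ with $0\le\phi\le1$,*

$$\int\phi^n\kappa^s\le C_{\phi,s}\Big(1+\mathcal D+\int\phi^nv^{ps}\Big).$$

*Proof.* Put $K=1+\kappa$ and $\beta=\mu K^{s-2}$. Multiply $\mu=-\Delta v-v^p$ by $\phi^n\beta\chi_\eta$ and integrate by parts. By (8), the term containing $\nabla\chi_\eta$ vanishes as $\eta\to0$. We have

$$|\beta|\le K^{s-1},\qquad|\nabla\beta||\nabla v|\le CK^{s-2}\big(|g|\sqrt q+v^pq\big),$$

and, since $v/\phi^2\le v^p+\phi^{-(d+2)}$,

$$|\nabla v|/\phi\le\varepsilon q+C_\varepsilon\big(v^p+\phi^{-(d+2)}\big).$$

Consequently,

$$\int\phi^n\mu^2K^{s-2}\le C\int\phi^n\Big[K^{s-2}|g|\sqrt q+K^{s-2}v^pq+K^{s-1}\big(\varepsilon q+C_\varepsilon v^p+C_\varepsilon\phi^{-(d+2)}\big)\Big].$$

Insert $q\le\Lambda K+z$. Because $K\ge1$ and $s\le3$, we have $K^{s-3/2}\le K^{s/2}$, $K^{s-2}\le K^{s/3}$ and $K^{s-1}\le K^{2s/3}$. Also, $K^{s-1}v^p\le\varepsilon'K^s+C_{\varepsilon'}v^{ps}$ for every $\varepsilon'>0$. By Young's inequality, the bracket is at most

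$$C\varepsilon K^s+C_\varepsilon\big(v^{ps}+|g|^2+z^3+\phi^{-n}\big).$$

Finally, $K^s\le C(\mu^2K^{s-2}+1+v^{ps})$. Choose $\varepsilon$ small and apply Proposition 7. ∎

**Lemma 9.** *There is $\varepsilon_0=\varepsilon_0(d)>0$ such that $\int_{B_{4r}(x)}v\le\varepsilon_0$ implies*

$$\int_{B_r(x)}(\kappa^3+q^3)\le C_r(1+\mathcal D).$$

*Proof.* Let $\ell=\min\{r,\mathcal D^{-1/(2d+6)}\}$. We claim that $v\le\ell^{-d}$ on $B_{2r}(x)$.

Suppose this fails at $x_1$. Let $y$ maximize $(2\ell-|y-x_1|)^dv(y)$ over $B_{2\ell}(x_1)$, and put $\lambda=v(y)^{-1/d}$. Then $2\lambda<2\ell-|y-x_1|$. Hence $\tilde v=v^{\lambda,y}$ satisfies

$$\tilde v(0)=1,\qquad\tilde v\le2^d\text{ on }B_1,\qquad\mathcal D(\tilde v)\le1.$$

By Lemma 8 with $s=3$ and by (9), $\tilde v\ge1/2$ on a ball whose radius depends only on $d$. For small $\varepsilon_0$, this contradicts the bound on the mass.

The claim gives $\int_{B_{2r}(x)}v^{3p}\le\varepsilon_0\ell^{-(2d+6)}$. Now apply Lemma 8 and Proposition 7. ∎

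## 3. Classification of profiles

Let $\omega\in\{0,1\}$. An *$\omega$-profile* is a continuous, integrable function $w\ge0$ with the following properties:

- the set $\Omega=\{w>0\}$ is non-empty and connected;
- $w^p=o(1+\omega|x|^2)$ as $|x|\to\infty$;
- for some $c\in\mathbb R$, in the sense of distributions on $\mathbb R^d$,

$$\Delta w=(f-w^p)\mathbf 1_\Omega,\qquad f(x)=\frac\omega2|x|^2-c. \tag{10}$$

By elliptic regularity, $w\in W^{2,s}_{\rm loc}$ for all $s<\infty$, and $w$ is analytic in $\Omega$. No regularity of $\partial\Omega$ is assumed. Droplets are $0$-profiles.

### 3.1. Symmetry

**Lemma 10.** *Every profile has compact support and is radially non-increasing about some point. For $\omega=1$, this point is the origin.*

*Proof.* If $\omega=0$, then $c<0$. Otherwise $w$ would be superharmonic on $\mathbb R^d$, which is impossible for a non-negative, integrable $w\not\equiv0$.

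In both cases, therefore, $\Delta w\ge c_1(1+\omega|x|^2)$ in $\Omega$ for large $|x|$, with $c_1>0$. Suppose that $x_0\in\Omega$ is far from the origin. For a fixed small $c_2>0$, the function

$$w-c_2(1+\omega|x_0|^2)|x-x_0|^2$$

is subharmonic in $\Omega\cap B_1(x_0)$, positive at $x_0$, and non-positive on $\partial\Omega$. So it is positive somewhere on $\partial B_1(x_0)$. This contradicts the growth condition. Hence $\Omega$ is bounded.

Next we claim that, for a.e. $x\in\Omega$ and a.e. $x'$ with $f(x')\le f(x)$,

$$\Delta w(x)-\Delta w(x')\ge-\big(w(x)^p-w(x')^p\big). \tag{11}$$

This is clear if $x'\in\Omega$. If $x'\notin\Omega$, we need $f(x)\ge0$. The set $\{f<0\}$ is empty or a ball, and $w$ is superharmonic there. So this set is either disjoint from $\Omega$ or contained in it. In the first case $f(x)\ge0$. In the second case $f(x)\ge f(x')\ge0$.

Fix a unit vector $e$. Let $H_t=\{x\cdot e>t\}$, let $x^t$ be the reflection of $x$ in $\partial H_t$, and put $U_t(x)=w(x)-w(x^t)$. If $\omega=1$, we consider only $t\ge0$, so that $f(x^t)\le f(x)$ on $H_t$. Testing (11) with $(U_t)_+$ gives

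$$\int_{H_t}|\nabla(U_t)_+|^2\le C\int_{H_t}(U_t)_+^2.$$

By the Faber–Krahn inequality, the subset $H_t\cap\{U_t>0\}$ of $\Omega$ is either empty or has measure at least some fixed $c_3>0$.

Let $t_*$ be the least admissible number such that $U_t\le0$ in $H_t$ for all $t\ge t_*$. Assume that $\omega=0$ or $t_*>0$. If $U_{t_*}<0$ throughout $\Omega\cap H_{t_*}$, the above measure would tend to zero as $t\uparrow t_*$, contradicting minimality. Hence $U_{t_*}$ vanishes at some point of $\Omega\cap H_{t_*}$. Near this point,

$$\Delta U_{t_*}(x)\ge f(x)-f(x^{t_*})\ge0.$$

The strong maximum principle gives $U_{t_*}=0$ there, and so $f(x)=f(x^{t_*})$.

For $\omega=1$ this is impossible, so $t_*=0$ in every direction. For $\omega=0$, the interior of $\{x\in\Omega:U_{t_*}(x)=0\}$ is relatively closed in $\Omega$, by continuity and analyticity. So it equals $\Omega$, and $w$ is symmetric about $\partial H_{t_*}$. This plane contains the barycenter of $w$, and after a translation again $t_*=0$ in every direction. The claim follows. ∎

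### 3.2. The mass of a profile

**Proposition 11.** *Every $0$-profile is a droplet. Every $1$-profile is positive at the origin and has mass less than $M_c$.*

*Proof.* By Lemma 10 we may assume that $w=w(r)$ and $\Omega=B_R$, with $w(R)=w'(R)=0$. Differentiating (10), we find that $\varphi=-w'/r\ge0$ satisfies

$$-r^{d+1}\varphi'(r)=\int_0^rs^{d+1}\big(pw^{p-1}\varphi+\omega\big)\,ds. \tag{12}$$

Thus $\varphi$ is non-increasing, and therefore positive on $[0,R)$.

Let $M=\int w$, and let $u$ be either $(M/M_c)Q$ or $w$ itself. Match the layers of $u$ and $w$ by their mass, that is, define $\rho(r)$ by

$$\int_0^{\rho(r)}s^d|u'(s)|\,ds=\int_0^rs^d|w'(s)|\,ds,\qquad0\le r\le R.$$

Then $\rho$ is $C^1$ in $(0,R)$ with $\rho'>0$, and $\rho/r$ has a positive limit at $0$. Put

$$\vartheta=(r/\rho)^{d+2},\qquad a=r\rho'/\rho.$$

The function $\vartheta$ is continuous and positive on $[0,R]$, and $r\vartheta'=(d+2)(1-a)\vartheta$.

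A change of variables and the inequality $1/a\ge2-a$ give

$$\begin{aligned}
\frac1{2|B_1|}\int|\nabla u|^2&=\frac d2\int_0^Rr^{d-1}w'^2\,\frac\vartheta a\,dr\\
&\ge\frac d2\int_0^Rr^{d-1}w'^2\Big(\vartheta+\frac{r\vartheta'}{d+2}\Big)dr
=\frac1p\int_0^R\vartheta|w'|\,(-r^{d+1}\varphi')\,dr.
\end{aligned} \tag{13}$$

In the last step we integrated by parts; the boundary term $r^dw'^2\vartheta$ vanishes at both ends. Equality holds in (13) exactly when $a\equiv1$.

Next, $u(\rho(r))=\int_r^R|w'|\vartheta^{1/p}$. By Hölder's inequality, $u(\rho(r))^p\le w(r)^{p-1}\int_r^R|w'|\vartheta$. Fubini's theorem now yields

$$\frac1{(p+1)|B_1|}\int u^{p+1}=\int_0^Ru(\rho)^pr^d|w'|\,dr\le\int_0^R\vartheta|w'|\int_0^rs^{d+1}w^{p-1}\varphi\,ds\,dr.$$

Subtract this from (13) and use (12):

$$\mathcal E(u)\ge\frac{\omega|B_1|}{p(d+2)}\int_0^R\vartheta|w'|\,r^{d+2}\,dr. \tag{14}$$

For $u=w$, all of the above are equalities.

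Take $u=(M/M_c)Q$, for which (2) is an equality. Then (14) gives $M\le M_c$, with strict inequality if $\omega=1$. If $\omega=0$, the choice $u=w$ gives $\mathcal E(w)=0$, so $M\ge M_c$ by (2). In that case $M=M_c$, and equality holds in (14) for $u=Q$. Hence $a\equiv1$, so $\rho$ is linear and $w$ is a rescaling of $Q$. ∎

## 4. Compactness

Fix $\omega\in\{0,1\}$. We consider sequences $v_j\in\mathcal X$ with

$$\int v_j\le M,\qquad\mathcal D(v_j)\le D_0,\qquad\int\big|g_j+\omega\sqrt{v_j}\,x\big|^2\to0, \tag{15}$$

where $D_0\geq1$. We pass to subsequences without changing notation.

### 4.1. Convergence to a single profile

**Lemma 12.** *Assume (15). Suppose that on some ball $B$, the functions $v_j$ lie between two positive constants and $\mu_j$ is bounded in $L^3(B)$. Then there is an $\omega$-profile $w$ such that, along a subsequence, $v_j\to w$ uniformly on $B$ and locally uniformly in $\{w>0\}\supset B$.*

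*Proof.* Put $\bar\mu_j=\mu_j+\omega|x|^2/2$. If $v_j\ge h>0$ on a ball $B_r$, the Sobolev–Poincaré inequality gives

$$\inf_{c\in\mathbb R}\|\bar\mu_j-c\|_{L^3(B_r)}\le Cr^{1-d/6}h^{-1/2}\big\|g_j+\omega\sqrt{v_j}\,x\big\|_2. \tag{16}$$

We may therefore assume that $\bar\mu_j$ converges to a constant $c$ in $L^3(B)$. We may also assume that $v_j$ converges vaguely to a measure.

Call a ball *good* if on it $\bar\mu_j\to c$ in $L^3$ and $v_j$ converges uniformly to a function with positive infimum. By (9) and the Arzelà–Ascoli theorem, $B$ is good; the limit is identified by the vague limit. By (16), the same argument applies to any ball that meets a good ball and on which $v_j$ eventually lies between two positive constants.

Let $\Omega$ be the connected component containing $B$ of the union of all good balls, and let $w$ be the limit on $\Omega$. Then $w\in L^1(\Omega)$, and $\Delta w=f-w^p$ in $\Omega$.

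*Step 1: a lower bound on the size of good balls.* For $x\in\Omega$, put

$$h=w(x),\qquad K=|c|+\omega(1+|x|)^2+h^p,\qquad r_*=c_0\min\big\{1,\ (h/K)^{1/2},\ (h^3/D_0)^{1/(6-d)}\big\}.$$

We claim that, for small $c_0=c_0(d)$, the ball $B_{r_*}(x)$ is good and $h/2\le w\le2h$ on it.

Let $r_j\le r_*$ be maximal such that $h/2\le v_j\le2h$ on $B_{r_j}(x)$. For large $j$, these balls contain a fixed good ball. So (16) gives $\limsup\|\kappa_j\|_{L^3(B_{r_j}(x))}\le CKr_*^{d/3}$. By (9), the squared oscillation of $\sqrt{v_j}$ on $B_{r_j}(x)$ is at most

$$C\big(Kr_*^2+r_*^{2-d/3}D_0^{1/3}\big)+o(1)\le Cc_0^{1/3}h+o(1).$$

This is less than $h/16$ for small $c_0$ and large $j$. Since $v_j(x)\to h$, it forces $r_j=r_*$, which proves the claim.

*Step 2: continuity and growth.* Fix $\varepsilon>0$, and suppose that $h^p\ge\varepsilon(1+\omega|x|^2)$. Then $r_*\ge c_\varepsilon h^{-1/d}$. So $w$ has mass at least $c_\varepsilon'>0$ in $B_{r_*}(x)$, where $w\ge h/2$. Since $w$ is integrable, such points $x$ form a bounded set on which $w$ is bounded. Hence $w$ is bounded on bounded sets, and $w^p=o(1+\omega|x|^2)$ at infinity.

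Moreover, $w(x_n)\to0$ whenever $x_n$ tends to a point of $\partial\Omega$. Otherwise Step 1 would put that point in a good ball. Thus the extension of $w$ by zero is continuous.

*Step 3: zero contact angle.* On compact subsets of $\Omega$, we have $\kappa_j\to|f|+w^p$ in $L^3$. Proposition 7 and lower semicontinuity therefore give $|\nabla w|^2/w\in L^3(\Omega\cap B_R)$ for every $R$.

Test the equation in $\Omega$ with $\psi\chi(w/\eta)$, where $\psi\in C_c^\infty(\mathbb R^d)$. As in (8), the term containing $\chi'$ tends to zero as $\eta\to0$. This proves (10) on all of $\mathbb R^d$. ∎

### 4.2. Decomposition into profiles

A *component* of $(v_j)$ is a sequence $(W_j)$ of one of the following two types.

- **(I)** $W_j=w$ is a fixed $\omega$-profile, and $v_j\to w$ locally uniformly in $\{w>0\}$.
- **(II)** $W_j=Q_{\lambda_j,x_j}$ with $\lambda_j\to0$ and $x_j$ convergent, and $v_j^{\lambda_j,x_j}\to Q$ locally uniformly in $\{Q>0\}$.

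We call $(\lambda_j,x_j)$ the *frame* of the component; for type (I) it is $(1,0)$. Two frames are *equivalent* if $\lambda_j/\lambda_j'$, $\lambda_j'/\lambda_j$ and $|x_j-x_j'|/\lambda_j$ are bounded. Two sequences are *disjoint* if $\|\min\{W_j,W_j'\}\|_1\to0$. Along a subsequence, profiles placed in inequivalent frames are disjoint.

Every component satisfies $\|(W_j-v_j)_+\|_1\to0$. For finitely many pairwise disjoint sequences with this property,

$$\Big\|\Big(\sum_iW_j^i-v_j\Big)_+\Big\|_1\to0. \tag{17}$$

Along a subsequence, any two components are either disjoint or satisfy $\|W_j-W_j'\|_1\to0$. To see this, suppose that their frames are equivalent. In a common frame they converge to continuous functions $w,w'$ that agree on $\{w>0\}\cap\{w'>0\}$. This intersection is relatively open and closed in both of the connected positivity sets. So either it is empty, or $w=w'$.

**Proposition 13.** *Assume (15). Along a subsequence, there are finitely many pairwise disjoint components such that $v_j-\sum_iW_j^i\to0$ in $L^1_{\rm loc}$.*

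*Proof.* Suppose that some pairwise disjoint components, possibly none, have been found. Put $R_j=(v_j-\sum_iW_j^i)_+$. If $R_j\to0$ in $L^1_{\rm loc}$, we are done by (17). Otherwise we may assume that $\int_{B_R}R_j\ge3\varepsilon>0$ for some $R$, and we construct a further component.

*Step 1: discarding low and high-pressure regions.* By Lemma 8 with $s=1/p$, the integrals $\int_{B_R}\kappa_j^{1/p}$ are bounded. Therefore

$$\int_{B_R\cap\{|\mu_j|>Av_j^p\}}v_j\le A^{-1/p}\int_{B_R}\kappa_j^{1/p}\le\varepsilon$$

for a large $A$. With $\eta=\varepsilon/|B_R|$, the set

$$G_j=\{x\in B_R:\ v_j>\eta,\ |\mu_j|\le Av_j^p\}$$

then satisfies $\int_{G_j}R_j\ge\varepsilon$.

*Step 2: choice of a ball.* To each $x\in G_j$, attach the largest ball centered at $x$, of radius at most $v_j(x)^{-1/d}$, on which $v_j(x)/2\le v_j\le2v_j(x)$. By Besicovitch's covering theorem, one of these balls $B^j$ satisfies

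$$\int_{B^j\cap G_j}R_j\ge\theta\int_{B^j}v_j,\qquad\theta=c\,\varepsilon/M. \tag{18}$$

Let $x_j$ be its center, and put $\lambda_j=v_j(x_j)^{-1/d}\le\eta^{-1/d}$.

In the frame $(\lambda_j,x_j)$, the ball becomes $B_{r_j}$ with $r_j\le1$. The rescaled function lies between $1/2$ and $2$ there, and its dissipation is bounded. By (18), the rescaled pressure is at most $2^pA$ in modulus on a subset of measure at least $\theta|B_{r_j}|/4$. The Sobolev–Poincaré inequality therefore bounds it in $L^3(B_{r_j})$, uniformly in $j$.

If $r_j<1$, the rescaled function takes the value $1/2$ or $2$ on $\partial B_{r_j}$. So (9) shows that $\inf r_j>0$. In particular, $\int_{B^j}R_j$ is bounded away from zero.

*Step 3: the new component.* Pass to a subsequence along which $r_j$, $x_j$ and $\lambda_j$ converge.

If $\lim\lambda_j>0$, apply Lemma 12 to $v_j$, on a ball slightly smaller than the limit of the $B^j$. This gives a component of type (I).

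If $\lambda_j\to0$, then $\mathcal D(v_j^{\lambda_j,x_j})\to0$. Apply Lemma 12 with $\omega=0$ to the rescaled functions, on a ball of radius slightly less than $\lim r_j$. By Proposition 11, this gives a component of type (II), after an adjustment of the frame.

In both cases, the new component $W_j$ satisfies $v_j-W_j\to0$ in $L^1$ on balls that carry a fixed positive amount of the mass of $R_j$. Since $R_j\le(v_j-W_j^i)_+$, we cannot have $\|W_j-W_j^i\|_1\to0$ for any $i$. So $W_j$ is disjoint from all earlier components.

The process terminates. Indeed, each droplet has mass $M_c$. There is at most one $1$-profile, because all of these are positive at the origin. By (17), the total mass of the components is at most $M$. ∎

### 4.3. Quantization

For $v\in\mathcal X$ with $\mathcal I(v)<\infty$ and $\mathcal D(v)<\infty$, define

$$\bar{\mathcal D}(v)=\int|g+\sqrt v\,x|^2=\mathcal D(v)-2(d+2)\mathcal E(v)+\mathcal I(v). \tag{19}$$

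The identity follows by approximating $\zeta(x)=x$ in $N(v,\zeta)$.

**Proposition 14.** *Let $\int v_j=M>M_c$, $\sup\mathcal I(v_j)<\infty$ and $\bar{\mathcal D}(v_j)\to0$. Then $M=kM_c$ for an integer $k$. Along a subsequence, there are pairwise disjoint sequences of droplets such that*

$$\Big\|v_j-\sum_{i=1}^kQ_{\lambda_j^i,x_j^i}\Big\|_1\to0,\qquad\lambda_j^i\to0,\qquad x_j^i\to0.$$

*Proof.* Condition (15) holds with $\omega=1$. Since the $v_j$ are tight, the convergence in Proposition 13 takes place in $L^1$. Thus $v_j$ converges narrowly to

$$\nu=w+M_c\sum_{i=1}^k\delta_{y_i},\qquad y_i=\lim x_j^i,$$

where $w$ is zero or a $1$-profile. Since $\int w<M_c<M$, we have $k\ge1$.

Away from the $y_i$, the measure $\nu$ has no atoms. By Lemma 9, $v_j$ is locally bounded in $W^{2,3}$ there. It therefore converges to $w$ locally uniformly and in $H^1_{\rm loc}$ on that set.

Let $\zeta\in C_c^\infty$ be constant near each $y_i$. Since $N(v,\zeta)$ contains only derivatives of $\zeta$,

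$$N(w,\zeta)=\lim N(v_j,\zeta)=\lim\int\sqrt{v_j}\,g_j\cdot\zeta=-\int x\cdot\zeta\,d\nu.$$

On the other hand, (10) gives $N(w,\zeta)=-\int w\,x\cdot\zeta$. So $\sum_iy_i\cdot\zeta(y_i)=0$ for all such $\zeta$, and every $y_i$ is zero.

If $w\ne0$, then $w(0)>0$, and $v_j$ converges uniformly near the origin. This contradicts the presence of an atom of $\nu$ at the origin. Hence $w=0$. ∎

## 5. Long-time behavior

### 5.1. Self-similar variables and blow-up

Given a solution $u$, put

$$L(t)=(1+(d+4)t)^{1/(d+4)},\qquad\tau=\log L(t),\qquad v(\tau)=u(t)^{L(t),0}.$$

By (5), the function $\mathcal E(u(t))+\int_0^t\mathcal D(u)$ agrees a.e. with a non-increasing function that is at most $\mathcal E(u_0)$. Together with (3) and the scaling laws, this gives, in distributions,

$$\frac d{d\tau}\mathcal E(v)\le(d+2)\mathcal E(v)-\mathcal D(v),\qquad\frac d{d\tau}\mathcal I(v)=2(d+2)\mathcal E(v)-2\mathcal I(v).$$

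Let $\mathcal F=\mathcal E+\frac12\mathcal I$ and $\mathcal F_0=\mathcal F(u_0)$. By (19), for a.e. $\tau$,

$$\mathcal F(v(\tau))+\int_0^\tau\bar{\mathcal D}(v)\le\mathcal F_0,\qquad\frac d{d\tau}\mathcal I(v)=2(d+2)\mathcal F(v)-(d+4)\mathcal I(v). \tag{20}$$

In particular, $\mathcal I(v(\tau))\le C_0:=\max\{\mathcal I(u_0),2\mathcal F_0\}$.

*Proof of Theorem 3.* By Proposition 14, there is $\gamma=\gamma(d,M,C_0)>0$ such that $\bar{\mathcal D}\ge\gamma$ for all functions of mass $M$ and second moment at most $C_0$. Hence (20) gives $\mathcal F(v(\tau))\le\mathcal F_0-\gamma\tau$, and then

$$0\le\mathcal I(v(\tau))\le\mathcal I(u_0)+(d+2)\big(2\mathcal F_0\tau-\gamma\tau^2\big).$$

This bounds $\tau$, and therefore the lifespan. By Theorem 2, $\|\nabla u(t)\|_2$ is unbounded for a maximal solution. ∎

### 5.2. Resolution into droplets

*Proof of Theorem 4.* By (3) and (5), a global solution has $\mathcal E(u(t))\ge0$ for a.e. $t$. So (5) and (20) give

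$$\int_0^\infty\bar{\mathcal D}(v)\,d\tau\le\mathcal F_0,\qquad\int_t^\infty\mathcal D(u)\le\mathcal F_0L(t)^{-(d+2)}. \tag{21}$$

Define

$$\delta(\tau)=\inf\Big\{\Big\|v(\tau)-\sum_{i=1}^kQ^i\Big\|_1+\sum_{i<l}\|\min\{Q^i,Q^l\}\|_1\Big\},$$

where the infimum is over all droplets $Q^1,\dots,Q^k$. The function $\delta$ is continuous.

*Step 1: the large scale.* By (21), there are times $\tau'\in[\tau,\tau+1]$ with $\bar{\mathcal D}(v(\tau'))\to0$ as $\tau\to\infty$. Proposition 14 applies at these times, so $\liminf\delta=0$. Equation (4) gives

$$\Big|\frac d{d\tau}\int\psi v\Big|\le C_\psi\bar{\mathcal D}(v)^{1/2}.$$

It follows that $v(\tau)$ converges narrowly, as $\tau\to\infty$, to a point mass at the origin.

Consequently, if $\tau_j\to\infty$ and $\limsup\|(Q_{\lambda_j,x_j}-v(\tau_j))_+\|_1<M_c$, then $\lambda_j\to0$ and $x_j\to0$. It thus remains to prove that $\delta(\tau)\to0$.

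Suppose not. Then there are $\tau_j\to\infty$ with $\delta(\tau_j)=\delta_*$ for some $\delta_*\in(0,M_c/2)$. Choose droplets $Q_j^i$ with $\|v(\tau_j)-\sum_iQ_j^i\|_1\le2\delta_*$. Their scales tend to zero. Along a subsequence, their frames fall into equivalence classes. Fix a class with $n$ members, and a frame $(\lambda_j,x_j)$ in it.

*Step 2: the scale of a droplet.* Let $t_j$ correspond to $\tau_j$. Put $\ell_j=L(t_j)\lambda_j$, $y_j=L(t_j)x_j$, and

$$u_j(s)=u(t_j+\ell_j^{d+4}s)^{\ell_j,y_j},\qquad0\le s\le1.$$

Then $u_j$ satisfies (4), and $u_j(0)=v(\tau_j)^{\lambda_j,x_j}$. By (21),

$$\int_0^1\mathcal D(u_j)\,ds\le\mathcal F_0\lambda_j^{d+2}\to0. \tag{22}$$

Hence, along a subsequence, $u_j(s)$ converges vaguely, uniformly in $s$, to a measure $\nu$ that does not depend on $s$.

Choose $s_j$ with $\mathcal D(u_j(s_j))\to0$, and apply Proposition 13 with $\omega=0$ to $u_j(s_j)$. We find that $\nu$ is the sum of finitely many atoms and a function $w$. This function is a finite sum of droplets with disjoint positivity sets, and $u_j(s_j)\to w$ locally uniformly in $\{w>0\}$.

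In the present frame, the $n$ droplets of the class converge to a function $P$ of mass $nM_c$, and $\limsup\|(P-u_j(0))_+\|_1\le2\delta_*$. Taking absolutely continuous parts in the limit gives $\int w\ge nM_c-2\delta_*$. So $w$ consists of at least $n$ droplets.

*Step 3: strong convergence at $s=0$.* Each point of $\{w>0\}$ is the center of a ball $B_{4r}$ whose closure lies in $\{w>0\}$ and has $\nu$-measure less than $\varepsilon_0$. For large $j$, Lemma 9 then applies to $u_j(s)$ on this ball for a.e. $s$. For $0\le\phi\in C_c^\infty(B_r)$, we have

$$\frac d{ds}\int\phi u_j^2=-2\int\sqrt{u_j}\,g_j\cdot\nabla(\phi u_j).$$

This follows from (4) by spatial mollification, because (6) gives $\sqrt{u_j}\,g_j\in L^1(0,1;L^2)$. Since $u_j|\nabla u_j|^2=2u_j^2q_j$, Lemma 9 bounds the right-hand side by

$$C\mathcal D(u_j)^{1/2}\big(1+\mathcal D(u_j)\big)^{1/2}.$$

By (22), it follows that

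$$\lim\int\phi\,u_j(0)^2=\lim\int\phi\,u_j(s_j)^2=\int\phi w^2.$$

Together with vague convergence, this gives $u_j(0)\to w$ in $L^2_{\rm loc}(\{w>0\})$. Thus each droplet $W$ in $w$ satisfies $\|(W-u_j(0))_+\|_1\to0$.

*Step 4: counting.* From each class, take as many of these droplets as the class has members, and undo the rescaling. We obtain $k$ pairwise disjoint sequences of droplets $W_j^i$ with $\|(W_j^i-v(\tau_j))_+\|_1\to0$. Their total mass is $M$, so (17) yields $\|v(\tau_j)-\sum_iW_j^i\|_1\to0$. Hence $\delta(\tau_j)\to0$, which contradicts $\delta(\tau_j)=\delta_*$. ∎

## Appendix A. Existence of solutions

*Proof of Theorem 2.* We use minimizing movements [1, Chapters 2–3] with the flow interchange estimate of [16], as in [7], after truncating the energy. Put

$$\mathcal U(v)=\frac1{p+1}\int v^{p+1},\qquad R=\mathcal U(u_0)+1,\qquad\tilde{\mathcal E}(v)=\frac12\|\nabla v\|_2^2-\min\{\mathcal U(v),R\}.$$

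Sets of densities of mass $M$ with bounded $H^1$-norm and second moment are relatively compact in $L^1\cap L^{p+1}$. Thus $\tilde{\mathcal E}$ is bounded below, and its sublevel sets are narrowly compact within balls of the Wasserstein metric $W_2$.

*The scheme.* Fix a time step $h>0$ and set $u^0=u_0$. For $0<\sigma\le h$, let $u^{n,\sigma}$ minimize $W_2^2(\cdot,u^{n-1})/(2\sigma)+\tilde{\mathcal E}$, and put $u^n=u^{n,h}$. De Giorgi's identity [1, Theorem 3.1.4] reads

$$\tilde{\mathcal E}(u^n)+\frac{W_2^2(u^n,u^{n-1})}{2h}+\int_0^h\frac{W_2^2(u^{n,\sigma},u^{n-1})}{2\sigma^2}\,d\sigma=\tilde{\mathcal E}(u^{n-1}). \tag{23}$$

At time $t=(n-1)h+\sigma$, define the interpolants $\bar u_h(t)=u^n$ and $\tilde u_h(t)=u^{n,\sigma}$. Both are bounded in $H^1$ and lie within $W_2$-distance $C(t+h)^{1/2}$ of $u_0$. Along a subsequence, both converge for every $t$, in $L^1\cap L^{p+1}$, to the same $W_2$-continuous curve $u$. By compactness, there is $T_0>0$ such that $\mathcal U<R$ on both interpolants for $t\le T_0$ and small $h$. So the truncation is inactive on $[0,T_0]$.

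*Two variations.* Let $v=u^{n,\sigma}$, and let $\pi$ be an optimal plan from $v$ to $u^{n-1}$. Varying $v$ along the flow of $\zeta$ gives

$$N(v,\zeta)=-\frac1\sigma\int(x-y)\cdot\zeta(x)\,d\pi(x,y). \tag{24}$$

Now vary $v$ along the heat flow. Its evolution variational inequality for the entropy $\mathcal H(v)=\int v\log v$, together with the bound on $\|v^p\|_2$, gives

$$\sigma\|\Delta v\|_2^2\le2\big(\mathcal H(u^{n-1})-\mathcal H(v)\big)+C\sigma. \tag{25}$$

Hence $v\in H^2$, and (24) implies $\mathcal D(v)\le W_2^2(v,u^{n-1})/\sigma^2$.

*The limit.* The entropy is bounded on the iterates. Summing (25) therefore bounds $\bar u_h$ in $L^2(0,T_0;H^2)$. So $u(t)\in H^2$ for a.e. $t$, and along a further subsequence $\bar u_h(t)\to u(t)$ in $H^1$ for a.e. $t$. By (24),

$$\int\psi(u^n-u^{n-1})=-hN(u^n,\nabla\psi)+O\big(W_2^2(u^n,u^{n-1})\big).$$

The errors sum to $O(h)$, so (4) follows.

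By (6), sequences with bounded dissipation and $H^1$-norm are relatively compact in $H^1_{\rm loc}$. The definition of $\mathcal D$ as a supremum then gives, for a.e. $t$,

$$\mathcal D(u(t))\le\liminf\mathcal D(\bar u_h(t)),\qquad\mathcal D(u(t))\le\liminf\mathcal D(\tilde u_h(t)).$$

Sum (23), starting from $s=0$ or from a time $s$ of strong $H^1$-convergence. Fatou's lemma yields (5). We have constructed a solution on $[0,T_0)$.

*Continuation.* By Zorn's lemma, this solution has a maximal extension. Suppose that a solution has $T<\infty$ and $\sup_{t<T}\|\nabla u(t)\|_2<\infty$. By (3) and (4), it has a weak $H^1$-limit $u(T)$ with mass $M$ and finite second moment. Moreover, $\mathcal E(u(T))\le\liminf_{t\uparrow T}\mathcal E(u(t))$. Restarting from $u(T)$ extends the solution and preserves (5). So such a solution is not maximal. ∎

## References

[1] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

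[2] H. Berestycki, L. Nirenberg, On the method of moving planes and the sliding method, *Bol. Soc. Brasil. Mat.* 22 (1991).

[3] F. Bernis, Integral inequalities with applications to nonlinear degenerate parabolic equations, in *Nonlinear Problems in Applied Mathematics*, SIAM, 1996.

[4] A. L. Bertozzi, M. C. Pugh, Long-wave instabilities and saturation in thin film equations, *Comm. Pure Appl. Math.* 51 (1998).

[5] A. L. Bertozzi, M. C. Pugh, Finite-time blow-up of solutions of some long-wave unstable thin film equations, *Indiana Univ. Math. J.* 49 (2000).

[6] S. Bian, Steady states and dynamics of a higher dimensional thin film equation, arXiv:2602.18827.

[7] J. A. Carrillo, A. Esposito, C. Falcó, A. Fernández-Jiménez, Competing effects in fourth-order aggregation-diffusion equations, arXiv:2307.14706.

[8] M. G. Delgadino, X. Yan, Y. Yao, Uniqueness and nonuniqueness of steady states of aggregation-diffusion equations, *Comm. Pure Appl. Math.* 75 (2022).

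[9] L. Giacomelli, G. Grün, J. Utley, Integral inequalities for the thin-film equation in multiple space dimension: improvements and applications, preprint, cvgmt.sns.it, paper 7847.

[10] G. Grün, On Bernis' interpolation inequalities in multiple space dimensions, *Z. Anal. Anwend.* 20 (2001).

[11] D. Horstmann, G. Wang, Blow-up in a chemotaxis model without symmetry assumptions, *European J. Appl. Math.* 12 (2001).

[12] J. Jendrej, A. Lawrie, W. Schlag, Continuous in time bubble decomposition for the harmonic map heat flow, *Forum Math. Pi* 13 (2025).

[13] P. Li, S.-T. Yau, On the parabolic kernel of the Schrödinger operator, *Acta Math.* 156 (1986).

[14] P.-L. Lions, C. Villani, Régularité optimale de racines carrées, *C. R. Acad. Sci. Paris* 321 (1995).

[15] J.-G. Liu, J. Wang, A generalized Sz. Nagy inequality in higher dimensions and the critical thin film equation, *Nonlinearity* 30 (2017). See also arXiv:1712.10208.

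[16] D. Matthes, R. J. McCann, G. Savaré, A family of nonlinear fourth order equations of gradient flow type, *Comm. Partial Differential Equations* 34 (2009).

[17] L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, *Comm. Pure Appl. Math.* 38 (1985).

[18] H. Osberger, D. Matthes, Convergence of a fully discrete variational scheme for a thin-film equation, arXiv:1509.01513.

[19] J. Serrin, A symmetry problem in potential theory, *Arch. Rational Mech. Anal.* 43 (1971).

[20] D. Slepčev, Linear stability of selfsimilar solutions of unstable thin-film equations, *Interfaces Free Bound.* 11 (2009).

[21] D. Slepčev, M. C. Pugh, Selfsimilar blowup of unstable thin-film equations, *Indiana Univ. Math. J.* 54 (2005).

[22] M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, *Math. Z.* 187 (1984).

[23] T. P. Witelski, A. J. Bernoff, A. L. Bertozzi, Blowup and dissipation in a critical-case unstable thin film equation, *European J. Appl. Math.* 15 (2004).
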